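\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks=false]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\defi}[1]{\textsf{#1}}

\title{The Dimension Conjecture Fails For Two Equations And The Jacobi Bound Holds For Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

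\begin{document}

\begin{abstract}
We prove that two equations define every Kolchin closed set over a nonconstant differential field of characteristic zero, so that the Dimension Conjecture and the Jacobi Bound Conjecture are false. We also prove that the Jacobi bound holds for all systems of $n$ nonzero equations in $n$ variables exactly when $n\leq 3$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper determines the numbers of equations for which the Dimension Conjecture and the Jacobi Bound Conjecture hold. It also gives an unconditional replacement for the Jacobi bound.

Informally, the first conjecture says that each differential equation uses up at most one arbitrary function. The second predicts how many constants of integration can remain once no arbitrary functions do. Both are in Ritt's list of problems \cite[Appendix]{Ritt1950}.

To state them, let $K$ be an ordinary differential field of characteristic zero. A \defi{component} of a system $u_1,\ldots,u_m\in K\{x_1,\ldots,x_n\}$ is a prime $P$ minimal over the differential ideal $[u_1,\ldots,u_m]$. Its \defi{dimension} $\dim(P)$ and \defi{differential dimension} $\dim^\partial(P)$ are the transcendence degree and the differential transcendence degree of its function field $\kappa(P)$ over $K$. For $m=n$ put
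\[
J(u_1,\ldots,u_n)=\max_{\rho\in S_n}\sum_{i=1}^n\ord_{x_{\rho(i)}}(u_i).
\]
An absent variable has order $-\infty$ in the \defi{strong} convention and order $0$ in the \defi{weak} one.

\begin{conjecture}[Dimension Conjecture]\label{C:dc}
If $m<n$, every component $P$ of $u_1,\ldots,u_m$ has $\dim^\partial(P)\geq n-m$.
\end{conjecture}

\begin{conjecture}[Jacobi Bound Conjecture]\label{C:jbc}
Every component $P$ of $u_1,\ldots,u_n$ of finite dimension has $\dim(P)\leq J(u_1,\ldots,u_n)$.
\end{conjecture}

Ritt proved Conjecture~\ref{C:dc} for $m=1$ \cite[Ch.~III]{Ritt1950}, and Conjecture~\ref{C:jbc} for linear systems and for $n\leq2$ \cite{Ritt1935}. Lando proved the weak bound for first order systems \cite{Lando1970}. The strong bound is known under regularity hypotheses on the component \cite{KMP2009,Ollivier,DZBa}. Cohn showed that the second conjecture implies the first \cite{Cohn1983}. The converse, over a differentially closed field, is the main theorem of Dupuy and Zureick-Brown \cite{DZBb}. Li \cite{Li2026} has since proved the equivalence for any number of derivations, and has shown that both conjectures follow from the nonlinear form of Janet's conjecture.

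Our first theorem shows that the hypothesis of \cite{DZBb} fails as badly as Ritt's theorem on one equation allows.

\begin{theorem}\label{T:two}
Suppose that the derivation of $K$ is nonzero. There are $F,G\in K\{x,y,z\}$ with
\[
\sqrt{[F,G]}=[x,y,z].
\]
Consequently, for every $n$, every radical differential ideal of $K\{x_1,\ldots,x_n\}$ has the form $\sqrt{[f,g]}$.
\end{theorem}

Ritt's analogue of Kronecker's theorem \cite[Ch.~VII]{Ritt1950} gives $n+1$ equations. The hypothesis on $K$ is necessary: over a field of constants, the constant solutions and Krull's theorem show that the origin needs $n$ equations.

Our second theorem recovers part of the conclusion of \cite{DZBb} with no conjectural input and no regularity hypothesis.

\begin{theorem}\label{T:bound}
Let $n\geq2$ and $u_1,\ldots,u_n\in K\{x_1,\ldots,x_n\}$, with $u_1\neq0$. Let $c_1\geq\cdots\geq c_n$ and $d_1,\ldots,d_n$ be integers such that $\ord_{x_j}(u_i)\leq d_j-c_i$ for all $i,j$, in the strong convention. Then every component $P$ of finite dimension satisfies
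\begin{equation}\label{E:bound}
\dim(P)\leq d_1+\cdots+d_n-c_1-(n-2)c_{n-1}-c_n.
\end{equation}
\end{theorem}

The Jacobi bound would have $c_2+\cdots+c_{n-1}$ in place of $(n-2)c_{n-1}$, and the two agree when $n=3$. The Greenspan bound, proved by Cohn \cite{Cohn1980}, corresponds to the smaller quantity $(n-2)c_n$. Together the two theorems give the exact thresholds.

\begin{theorem}\label{T:thresholds}
Let $K$ be any ordinary differential field of characteristic zero.
\begin{enumerate}
\item The Dimension Conjecture is false for every pair $n>m\geq2$.
\item The strong Jacobi bound holds for three nonzero equations in three variables.
\item The weak Jacobi bound, and hence the strong one, fails for $n$ nonzero equations in $n$ variables for every $n\geq4$. It fails for $n=3$ if one equation may be zero.
\end{enumerate}
The counterexamples have coefficients in $\QQ$.
\end{theorem}

For each $n\geq4$ the counterexamples attain \eqref{E:bound} up to an additive constant, while their dimension tends to infinity. We do not claim that \eqref{E:bound} is attained for every order matrix. Janet's conjecture in its nonlinear form is false as well (Remark~\ref{R:pde}).

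\subsection{Strategy of proof}

For Theorem~\ref{T:two} we look for a surface $F=0$ with a function which tends to zero at the origin and has no other zeros nearby.
\medskip

\noindent\underline{\emph{The Riccati Trick}}:
The Riccati equation has degree two but has infinitely many solutions in $\QQ(t)$. Its homogenization $W$ is therefore smaller than a form $g$ whose roots are such solutions, however large the degree of $g$. For $\deg g=4$, the function $W^2/g$ has degree zero, is small when $Wg$ is small for its degree, and has no zeros where $Wg\neq0$. This produces a function without zeros on a cover of the punctured plane which is small except in certain directions. Two nested covers handle all directions (Section~\ref{S:isolated}). The use of a Wronskian against a form of higher degree goes back to Ritt's anomalous intersections \cite[Ch.~VII]{Ritt1950}.
\medskip

\noindent\underline{\emph{The Gauss Norm Trick}}:
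The function so obtained is only defined away from the origin. Section~\ref{S:gauss} shows that a power of it is a polynomial. The criterion used there is a form of the spectral radius formula \cite[Ch.~1]{Berkovich1990}, and it plays the role usually played by Levi's lemma \cite{Levi1942}.
\medskip

\noindent\underline{\emph{Removing components}}:
At this stage the origin is an isolated zero, but there may be others. A third use of the Riccati trick deletes them without adding an equation (Section~\ref{S:removal}).
\medskip

\noindent\underline{\emph{One equation at a regular point}}:
Theorem~\ref{T:bound} needs a version of Ritt's theorem on one equation in which affine space is replaced by a system with nonvanishing separants. We prove it in Section~\ref{S:regular} by running Ritt's Newton polygon method \cite[Ch.~III]{Ritt1950} in a field where the auxiliary equations have unique solutions. The concluding argument with nested balls is a standard one; see \cite{Kuhlmann2011}.

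\section{Background}

\subsection{Notation and Conventions}
All rings are commutative $\QQ$-algebras. Parentheses denote ideals and square brackets denote differential ideals. We write $V(f_1,\ldots,f_m)$ for the set of \emph{differential} primes containing the $f_i$, and we evaluate elements at a prime in its residue field.

We use the following facts from \cite{Kolchin1973} without comment. Primes minimal over a differential ideal are differential, so the radical of a differential ideal is an intersection of differential primes. Every radical differential ideal of $K\{x_1,\ldots,x_n\}$ is the radical of a finitely generated differential ideal, and has finitely many minimal primes.

For a differential ring $R$, the \defi{Taylor map} $R\to R[[T]]$, $a\mapsto\sum a^{(i)}T^i/i!$, is a ring homomorphism.

\subsection{Characteristic Sets and Transversals}

\begin{theorem}[{\cite[Chs.~I and IV]{Kolchin1973}}]\label{T:char}
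Fix a ranking on $K\{x_1,\ldots,x_n\}$, and let $A_1\prec\cdots\prec A_s$ be a characteristic set of a prime differential ideal $P$.
\begin{enumerate}
\item The leaders are derivatives of distinct variables, no $A_i$ involves a proper derivative of a leader, and the initials and separants are not in $P$.
\item Let $0\neq u\in P$, and let $A_1,\ldots,A_r$ be the elements whose leaders are at most the leader of $u$. Then $r\geq1$, and $hu\in[A_1,\ldots,A_r]$ for some $h\notin P$.
\item If $\dim(P)<\infty$, then $s=n$ and $\dim(P)$ is the sum of the orders of the leaders.
\end{enumerate}
\end{theorem}

\begin{theorem}[Jacobi, Egerv\'ary; see \cite{Ollivier}]\label{T:egervary}
For every integer matrix $(a_{ij})$ of size $n\times n$ there are integers $c_i,d_j$ with $a_{ij}\leq d_j-c_i$ and $\sum d_j-\sum c_i=\max_{\rho\in S_n}\sum a_{i,\rho(i)}$.
\end{theorem}

\subsection{Hahn Series}
A \defi{Hahn series} is a formal series whose exponents form a well-ordered subset of an ordered abelian group. \defi{Neumann's lemma} \cite{Neumann1949} says that a sum of finitely many well-ordered sets is well-ordered, with each element represented in finitely many ways, and that the same holds for the semigroup generated by a well-ordered set of positive elements. Hahn series over a field form a valued field in which every chain of balls has a common point \cite[Ch.~3]{ADH2017}.

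\section{The Gauss Norm Trick}\label{S:gauss}

In this section $M$ is a ring, $I=(f_1,\ldots,f_m)$ is an ideal, and $U\subset\Spec M$ is the open subscheme on which some $f_i$ is nonzero.

\begin{definition}
A \defi{seminorm near $I$} is a map $|\cdot|\colon M\to[0,1]$ with
\[
|0|=0,\quad |1|=1,\quad |ab|=|a||b|,\quad |a+b|\leq\max(|a|,|b|),
\]
whose \defi{radius} $\lambda=\max_i|f_i|$ satisfies $0<\lambda<1$. If $M$ is a differential ring, the seminorm is \defi{differential} when $|a'|\leq|a|/\lambda$ for all $a\in M$.
\end{definition}

Units of $M$ have seminorm $1$. The kernel of a seminorm near $I$ is a point of $U$, and the seminorm induces an absolute value on its residue field. Hence $|H|\in[0,\infty)$ is defined for all $H\in\Ocal(U)$.

\begin{lemma}\label{L:exists}
If $M$ is a domain and $0\neq I\neq M$, then there is a seminorm near $I$.
\end{lemma}
\begin{proof}
Choose a valuation ring $R\supset M$ of the fraction field whose maximal ideal contains $I$. Then $IR=fR$ for a nonzero nonunit $f$. Localize $R$ at $\sqrt{fR}$ and divide by $\bigcap_n(f^n)$. The result is a valuation ring of rank one in which $f$ is a nonzero nonunit. Pull back its absolute value.
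\end{proof}

\begin{lemma}\label{L:gauss}
Let $M$ be a differential ring, and let $|\cdot|_0$ be a seminorm near $I$ of radius $\lambda$. Then
\[
|a|=\max_{i\geq0}|a^{(i)}|_0\,\lambda^i
\]
is a differential seminorm near $I$ of radius $\lambda$, and $|H|_0\leq|H|$ for all $H\in\Ocal(U)$.
\end{lemma}
\begin{proof}
This is the Gauss norm of radius $\lambda$ of the Taylor series of $a$, so it is multiplicative. The definition gives $|a'|\leq|a|/\lambda$ and $|a|_0\leq|a|\leq\max(|a|_0,\lambda)$. Hence the radius is $\lambda$, and some $f_i$ has $|f_i|_0=|f_i|=\lambda$. Writing $H=a/f_i^n$ in $M[1/f_i]$ gives the last claim.
\end{proof}

\begin{proposition}[Gauss Norm Trick]\label{P:extension}
Let $M$ be a differential ring and $H\in\Ocal(U)$. Suppose that $|H|<1$ for every differential seminorm near $I$. Then some positive power of $H$ is the restriction of an element of $I$.
\end{proposition}
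\begin{proof}
By Lemma~\ref{L:gauss}, $|H|<1$ for every seminorm near $I$. Let $A$ be the image of $M$ in $\Ocal(U)$, and let $B=A[1/H]\subset\Ocal(U)[1/H]$. Each element of $\Ocal(U)$ is multiplied into $A$ by a power of $I$. No nonzero element of $B$ is killed by a power of $I$, since $B$ embeds in $\prod_iM[1/f_i][1/H]$.

We claim that $IB=B$. Otherwise choose a prime $\qq\supset IB$. The ideal $IB_\qq$ is finitely generated and not nilpotent, so some prime $\pp\subset\qq$ does not contain $IB$. Lemma~\ref{L:exists}, applied to $B/\pp$, gives a seminorm near $I$ with $|1/H|\leq1$. Its restriction to $M$ has $|H|\geq1$, a contradiction.

Clearing denominators in $1\in IB$ gives $H^n\in IC$ for some $n\geq1$, where $C=A+AH+\cdots+AH^n$. Thus $H^{n+1}\in IC+IH^{n+1}$, and by iteration $H^{n+1}\in IC+I^kH^{n+1}$ for all $k$. For large $k$ the right side lies in $C$. So $C$ is a ring, and $H^{nk}\in I^kC\subset IA$ for large $k$.
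\end{proof}

\section{The Riccati Trick}

Through Section~\ref{S:removal} we work over $K=\QQ(t)$, with $t'=1$. In $K\{s,\xi\}$ put
\[
W=s^2+s'\xi-s\xi',\qquad \ell_i=s-\frac{\xi}{t+i},\qquad g_n=\ell_1\cdots\ell_n,\qquad \Pi=Wg_4.
\]
The functions $1/(t+i)$ solve $w'+w^2=0$. This gives the identity
\begin{equation}\label{E:riccati}
W=\xi\ell_i'-\xi'\ell_i+\Bigl(s+\frac{\xi}{t+i}\Bigr)\ell_i.
\end{equation}
We also have
\begin{equation}\label{E:monic}
W^3\equiv\Pi\equiv s^6\mod(\xi,\xi').
\end{equation}

\begin{lemma}[Riccati Trick]\label{L:riccati}
Let $s,\xi$ be elements of a differential $K$-algebra carrying a differential seminorm of radius $\lambda$. Let $\mu=\max(|s|,|\xi|)$.
\begin{enumerate}
\item We have $\lambda|W|\leq\mu^2$, and $\lambda|W|\mu^{n-2}\leq|g_n|\leq\mu^n$ for $n\geq3$.
\item If $|\Pi|\neq0$, then $\theta=|W|^3/|\Pi|$ satisfies $0<\theta\leq\lambda^{-2}$ and $\theta^2|\xi|^6\leq\lambda^{-3}|\Pi|$.
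\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\mu>0$. Any two of the linear forms $\ell_i$ span $s$ and $\xi$ over $K$, so $|\ell_i|<\mu$ for at most one $i$. Hence $|g_n|=\mu^{n-1}\min_{i\leq n}|\ell_i|$. By \eqref{E:riccati}, $\lambda|W|\leq\mu|\ell_i|$ for all $i$. This proves (1).

By (1), $\theta=|W|^2/|g_4|\leq|W|/(\lambda\mu^2)\leq\lambda^{-2}$. Also $\lambda|W|^2\mu^2\leq|\Pi|$, so
\[
\theta^2\leq\frac{|W|^2}{\lambda^2\mu^4}\leq\frac{|\Pi|}{\lambda^3\mu^6}.\qedhere
\]
\end{proof}

\section{Existence of an Isolated Zero}\label{S:isolated}

Let $b_1=5$, $b_2=5401$ and $n_j=20b_j$, so that $b_2-1=54n_1$. In $K\{x,y,z\}$ define, for $j=1,2$,
\begin{gather*}
\omega_1=W(x,y),\qquad\omega_2=W(y,x),\qquad\gamma_1=g_{n_1}(x,y),\qquad\gamma_2=g_{n_2}(y,x),\\
\xi_j=\omega_j^{b_j},\qquad\tau_j=\omega_j\gamma_j,\qquad s_1=z,\qquad s_{j+1}=\Pi(s_j,\xi_j)-\tau_j,\\
F_0=s_3^2-x^{18n_2}\gamma_1\gamma_2.
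\end{gather*}
Write $W_j=W(s_j,\xi_j)$ and $\Pi_j=\Pi(s_j,\xi_j)$. We apply Section~\ref{S:gauss} with
\[
M=K\{x,y,z\}/\sqrt{[F_0]},\qquad I=(x,y).
\]

\begin{lemma}\label{L:rho}
There is $\rho_j\in\Ocal(U)$ with $\gamma_j\rho_j=\omega_j^3$ which vanishes wherever $\omega_j$ does.
\end{lemma}
\begin{proof}
We first show that $\gamma_j$ divides $\omega_j^2$ near each $\pp\in U$. This is clear if $\gamma_j\notin\pp$, so let $\ell\in\pp$ be a linear factor of $\gamma_j$. The linear factors of $x\gamma_1\gamma_2$ are pairwise independent, so none of the others lies in $\pp$. Near $\pp$, the equation $F_0=0$ thus makes $\ell$ a unit times $s_3^2$. Then $\ell,\ell'\in(s_3)$, and $\omega_j\in(s_3)$ by \eqref{E:riccati}. Hence $\omega_j^2\in(\ell)=(\gamma_j)$.

Write locally $\omega_j^2=\gamma_j\sigma$. The function $\omega_j\sigma$ equals $\omega_j^3/\gamma_j$ where $\gamma_j\neq0$, and it vanishes where $\gamma_j=0$. Since $U$ is reduced, these functions glue to the required $\rho_j$.
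\end{proof}

By \eqref{E:monic} we can write $W_j^3-\Pi_j=\omega_j^{b_j-1}C_j$ with $C_j\in M$. Put
\[
H_j=1+\omega_j^{b_j-5}\rho_jC_j\in\Ocal(U).
\]
Then
\begin{equation}\label{E:H}
\tau_jH_j=\tau_j+W_j^3-\Pi_j=W_j^3-s_{j+1}.
\end{equation}

\begin{proposition}\label{P:small-unit}
Every differential seminorm near $I$ satisfies $0<|H_1H_2|<1$.
\end{proposition}
\begin{proof}
Let $\lambda=\max(|x|,|y|)$. Lemma~\ref{L:riccati}(1) gives
\begin{equation}\label{E:base}
|\omega_j|\leq\lambda,\qquad\lambda^{n_j-1}|\omega_j|\leq|\gamma_j|\leq\lambda^{n_j}.
\end{equation}

\noindent\emph{Step 1: $|s_{j+1}|\leq\lambda^{9n_j}$ for $j=1,2$.}
For $j=2$ this follows from $F_0=0$. Now \eqref{E:monic} and $\Pi_2=\tau_2+s_3$ give
\[
|s_2|^6\leq\max(|\tau_2|,|s_3|,|\xi_2|,|\xi_2'|)\leq\lambda^{b_2-1}=\lambda^{54n_1}.
\]

\noindent\emph{Step 2: $0<|H_j|\leq\lambda^{-2}$, and $|H_j|\leq\lambda^4$ if $|\omega_j|\geq\lambda^3$.}
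Suppose first that $|\omega_j|\leq\lambda^{n_j}$. Lemma~\ref{L:rho} and \eqref{E:base} give $|\rho_j|\leq|\omega_j|^2\lambda^{1-n_j}<1$, also when $|\omega_j|=0$. So $|H_j|=1$.

Suppose next that $|\omega_j|>\lambda^{n_j}$. Then $|\tau_j|>\lambda^{3n_j}$ by \eqref{E:base}, so $|s_{j+1}|<|\tau_j|^3\leq|\tau_j|$ by Step 1. Therefore $|\Pi_j|=|\tau_j|$. Since $W_j$ divides $\Pi_j$, we get $|W_j|^3\geq|\tau_j|^3>|s_{j+1}|$. By \eqref{E:H},
\[
|H_j|=|W_j|^3/|\Pi_j|.
\]
Lemma~\ref{L:riccati}(2) now gives $0<|H_j|\leq\lambda^{-2}$. If $|\omega_j|\geq\lambda^3$, it also gives
\[
|H_j|^2\leq\lambda^{-3}\,\lambda^{n_j+1}\,\lambda^{-18b_j}=\lambda^{2b_j-2}\leq\lambda^8.
\]

\noindent\emph{Step 3: $\max(|\omega_1|,|\omega_2|)\geq\lambda^3$.}
Let $h=\omega_1+\omega_2=x^2+y^2$. Direct expansion shows
\[
x^2y=y\omega_1-x'h+\tfrac12xh',\qquad y^3=yh-x^2y.
\]
Since $|xh'|\leq|h|$, we get $|y|^3\leq\max(|\omega_1|,|\omega_2|)$. The same holds for $|x|^3$ by symmetry.

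Steps 2 and 3 give $0<|H_1H_2|\leq\lambda^2$.
\end{proof}

\begin{proposition}\label{P:isolated}
There is $G_0\in K\{x,y,z\}$ such that $[x,y,z]$ is a component of $F_0,G_0$.
\end{proposition}
\begin{proof}
By Propositions~\ref{P:extension} and~\ref{P:small-unit}, some $G_0\in(x,y)$ restricts to a power of $H_1H_2$ on $U$. Both $F_0$ and $G_0$ lie in $[x,y,z]$, so they have a component $P\subset[x,y,z]$.

Suppose that $x$ and $y$ are not both in $P$. Lemmas~\ref{L:exists} and~\ref{L:gauss} give a differential seminorm near $(x,y)$ on $M/P$. Its pullback to $M$ has $|G_0|=0$, which contradicts Proposition~\ref{P:small-unit}. So $x,y\in P$. Then $F_0\equiv z^{72}$ modulo $P$, and $P=[x,y,z]$.
\end{proof}

\section{Removing Components}\label{S:removal}

\begin{proposition}\label{P:removal}
Let $R$ be a differential $K$-algebra and $a,b\in R$. Suppose that $V(a,b)=Y\amalg Y'$ with $Y$ and $Y'$ closed. Then $Y=V(F,G)$ for some $F,G\in R$.
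\end{proposition}
\begin{proof}
The ideals of $Y$ and $Y'$ are differential, and their sum lies in no differential prime. So some $e\in R$ equals $1$ on $Y$ and $0$ on $Y'$.
\medskip

\noindent\emph{Step 1: Preparation.}
For some $r\geq1$, a power of $e(1-e)$ lies in the ideal generated by the $a^{(i)}$ and $b^{(i)}$ with $i<r$. Put $s=a^r-b^{r+1}$, so that $V(s,b)=V(a,b)$.

Let $\pp$ be any prime, differential or not, containing $(b)+[s^6]$. The Taylor series of $a$ and $b$ modulo $\pp$ satisfy $a(T)^r=b(T)^{r+1}$ and $b(0)=0$. As $r$ and $r+1$ are coprime, both series vanish to order at least $r$. Hence $e(1-e)\in\pp$. It follows that for some $k\geq1$ and $j\geq0$,
\begin{equation}\label{E:prepared}
e^k(1-e)^k\in\bigl(b,\ s^6,\ (s^6)',\ \ldots,\ (s^6)^{(j)}\bigr).
\end{equation}

\noindent\emph{Step 2: The first equation.}
Put
\[
q=6j+16,\qquad\xi=b^{j+2}e^{kq+3},\qquad\tau=b^qe,\qquad F=\Pi(s,\xi)-\tau,\qquad M=R/[F].
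\]
Below, $W$ and $\Pi$ are evaluated at $(s,\xi)$. By \eqref{E:monic}, $F-s^6\in(b^{j+1})$, so its derivatives of order at most $j$ lie in $(b)$. Thus \eqref{E:prepared} gives
\begin{equation}\label{E:divides}
e^k(1-e)^k=bc\quad\text{for some }c\in M.
\end{equation}

\noindent\emph{Step 3: Two extensions of $W^3/\tau$.}
By \eqref{E:monic}, $W^3-\Pi=e^{kq+2}C$ for some $C\in R$. By \eqref{E:divides}, the element
\[
H_1=1+\frac{e\,c^qC}{(1-e)^{kq}}\in M[1/(1-e)]
\]
satisfies $\tau H_1=\tau+W^3-\Pi=W^3$.

Next consider $H=W^3/\tau\in M[1/e][1/b]$. A differential seminorm near $(b)$ on $M[1/e]$ has $|e|=1$ and $|b|=\lambda$. So $|\Pi|=\lambda^q$ and $|\xi|=\lambda^{j+2}$, and Lemma~\ref{L:riccati}(2) gives
\[
|H|^2\leq\lambda^{-3+q-6(j+2)}=\lambda<1.
\]
By Proposition~\ref{P:extension}, $H^N=bQ$ for some $N\geq1$ and $Q\in M[1/e]$.
\medskip

\noindent\emph{Step 4: The second equation.}
Choose $d\geq1$ so that $e^{d-1}Q$ and $(1-e)^{d-1}H_1^N$ are the images of elements $Q_0,Q_1\in R$. Choose $\alpha,\beta\in\ZZ[e]$ with $\alpha e^d+\beta(1-e)^d=1$, and put
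\[
G=\alpha\,e\,b\,Q_0+\beta\,(1-e)\,Q_1.
\]
We evaluate $G$ at a point of $V(F)$.
\begin{itemize}
\item If $\tau\neq0$, then $G=(\alpha e^d+\beta(1-e)^d)H^N=H^N$. This is nonzero, because $W$ divides $\Pi=\tau$.
\item If $e=0$, then $G=H_1^N=1$.
\item If $b=0$ and $e\neq0$, then $e=1$ by \eqref{E:divides}, so $G=0$.
\end{itemize}
On $V(b)$ we have $F=s^6$. So $V(F,G)$ is the set of points of $V(s,b)$ where $e\neq0$, which is $Y$.
\end{proof}

\section{One Equation at a Regular Point}\label{S:regular}

We return to an arbitrary $K$. This section is independent of Sections~\ref{S:gauss}--\ref{S:removal}. We state its goal now and prove it at the end.

\begin{proposition}\label{P:regular}
Let $P\subset K\{x_1,\ldots,x_n\}$ be a prime differential ideal of finite dimension, with characteristic set $A_1\prec\cdots\prec A_n$, and let $u\in P$. Suppose that $0\leq r\leq n-2$, or that $r=n-1$ and $u=0$. Then some prime differential ideal $P'\subsetneq P$ contains $A_1,\ldots,A_r$ and $u$.
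\end{proposition}

Let $(L,\partial_L)$ be a differentially closed field. Let $\Omega$ be the field of Hahn series $\sum c_{\alpha,\beta}E^\alpha\eps^\beta$ over $L$, with exponents $(\alpha,\beta)\in\QQ^2$ ordered lexicographically. Let $v$ be its valuation and $v_E$ the first coordinate of $v$. Let $\Xi$ multiply each term by its exponent $\alpha$, and give $\Omega$ the derivation
\[
\partial=\partial_L+\eps^{-1}\Xi.
\]
Thus $\eps'=0$ and $E'=E/\eps$.

Put $\oo=\{h\in\Omega: v_E(h)>0\}$. The projection $L+\oo\to L$ is a homomorphism of differential rings. The field $\Omega$ is complete for $v_E$, so formal power series over $L$ can be evaluated on $\oo$.

By a \defi{small series} we mean a formal power series over $L$, without constant term, in $z=(z_1,\ldots,z_l)$ and finitely many derivatives of $y=(y_1,y_2)$. Fix small series $\psi=(\psi_1,\ldots,\psi_l)$ and $\phi$.

\begin{lemma}\label{L:unique}
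For $B\in M_l(L+\oo)$, the operator $\partial-B$ is a bijection of $\oo^l$ preserving $v_E$. For each $y\in\oo^2$, the system $z'=\psi(y,z)$ has a unique solution $z(y)\in\oo^l$, and $v_E(z(y)-z(\tilde y))\geq v_E(y-\tilde y)$.
\end{lemma}
\begin{proof}
We have $\eps(\partial-B)=\Xi+\eps(\partial_L-B)$. The operator $\Xi$ is bijective on $\oo$ and preserves supports. The other summand shifts supports by a well-ordered set of positive exponents. By Neumann's lemma, the geometric series inverts the sum. The sum preserves $v$, so $\partial-B$ preserves $v_E$.

Now take $B=(\partial\psi/\partial z)(0)$ and $0<\delta\leq v_E(y)$. The map $z\mapsto(\partial-B)^{-1}(\psi(y,z)-Bz)$ preserves $\{v_E\geq\delta\}$, and there it raises $v_E$ of differences by at least $\delta$. Since $\delta$ may be arbitrarily small, the contraction principle gives the remaining claims.
\end{proof}

Fix $y_2\in\oo$, and define $\Phi\colon\oo\to\oo$ by $\Phi(p)=\phi(p,y_2,z(p,y_2))$. We need to describe the Taylor coefficients of $\Phi$.

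\begin{definition}
Let $\mathcal S_d$ be the localization of $L[X_1,\ldots,X_d]$ at all forms $\alpha+\sum_{i\in S}X_i$, with $\alpha\in\QQ_{\geq0}$ and $S\neq\emptyset$. A \defi{symbol} of degree $d$ is a Hahn series $\sigma$ in $E,\eps$ with coefficients in $\mathcal S_d$ and with $v_E(\sigma)\geq0$. On terms $h_i=c_iE^{\alpha_i}\eps^{\beta_i}$ with $\alpha_i>0$ it acts by
\begin{equation}\label{E:symbol}
\sigma(h_1,\ldots,h_d)=\Bigl(\prod_iE^{\alpha_i}\eps^{\beta_i}\Bigr)\sum_{m\in\ZZ_{\geq0}^d}\frac{\eps^{|m|}}{m!}\,\frac{\partial^m\sigma}{\partial X^m}\Big|_{X=(\alpha_1,\ldots,\alpha_d)}\,c_1^{(m_1)}\cdots c_d^{(m_d)}.
\end{equation}
By Neumann's lemma this extends term by term to a map $\oo^d\to\oo$.
\end{definition}

In other words, $X_i$ acts on the $i$th argument as $\eps\partial=\alpha_i+\eps\partial_L$.

\begin{lemma}\label{L:taylor}
For each $p\in\oo$ there are symmetric symbols $\sigma_d$ of degree $d$ such that
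\[
\Phi(p+h)-\Phi(p)=\sum_{d\geq1}\sigma_d(h,\ldots,h)\qquad\text{for all }h\in\oo.
\]
\end{lemma}
\begin{proof}
Maps given by symbols are closed under products in disjoint arguments, and under multiplication by $L+\oo$. By the Leibniz rule, $\eps\partial\circ\sigma$ is given by the symbol
\[
(\Xi+X_1+\cdots+X_d)\sigma+\eps\,\partial_L\sigma.
\]
By the definition of $\mathcal S_d$, the operator $\Xi+X_1+\cdots+X_d$ is bijective on symbols and preserves supports. So the geometric series of Lemma~\ref{L:unique} also inverts $\partial-B$ on vectors of symbols.

Let $\zeta=z(p+h,y_2)-z(p,y_2)$, and let $B$ be the value of $\partial\psi/\partial z$ at $(p,y_2,z(p,y_2))$. The equation for $\zeta$ expresses $(\partial-B)\zeta$ as a power series over $L+\oo$ in $\zeta$ and the derivatives of $h$. This series has no constant term, and its linear part does not involve $\zeta$. We can therefore solve the equation with symbols, one degree in $h$ at a time. The term of degree $d$ has $v_E\geq d\,v_E(h)$, so the sum converges. It equals $\zeta$ by uniqueness. Now substitute in $\phi$ and symmetrize.
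\end{proof}

A \defi{ball} is a set $D(p,\gamma)=\{p+h:v(h)\geq\gamma\}$, with $p\in\oo$ and $\gamma\in\QQ_{>0}\times\QQ$.

\begin{lemma}\label{L:balls}
Suppose that $\Phi$ is not constant, and let $D=D(p,\gamma)$.
\begin{enumerate}
\item The minimum $N(D)=\min_{q,\tilde q\in D}v(\Phi(q)-\Phi(\tilde q))$ exists in $\QQ^2$. As $q$ runs over $D$, the coefficient of $\Phi(q)$ at the exponent $N(D)$ takes every value in $L$.
\item The function $\gamma^*\mapsto N(D(p,\gamma^*))$ is strictly increasing and takes every value $\geq N(D)$.
\item If $v(\Phi(p))\geq N(D)$, then $\Phi$ has a zero in $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\gamma=(\alpha,\beta)$, and take the symbols of Lemma~\ref{L:taylor}. Not all of them vanish. For $\sigma_d\neq0$ let $e_d=v_E(\sigma_d)\geq0$.

Substitute $X_i=\alpha+\eps T_i$ in the coefficient of $E^{e_d}$ in $\sigma_d$. This gives a Hahn series in $\eps$ whose coefficients are symmetric polynomials in $T_1,\ldots,T_d$. It is nonzero. Indeed, a nonzero rational function has a nonzero Taylor series, and each monomial $T^m\eps^b$ arises from only one coefficient of $\sigma_d$. Let $f_d(\alpha)$ be its least exponent. In the corresponding coefficient replace $T^m$ by $c^{(m_1)}\cdots c^{(m_d)}$. By symmetry, the result is a nonzero differential polynomial $Q_d(c)$, homogeneous of degree $d$. Put
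\[
N_d(\gamma)=(e_d+d\alpha,\ f_d(\alpha)+d\beta).
\]
The function $N_d$ is an increasing bijection from $\QQ_{>0}\times\QQ$ onto $\QQ_{>e_d}\times\QQ$.

Let $v(h)\geq\gamma$, and let $c$ be the coefficient of $h$ at $\gamma$. In \eqref{E:symbol}, terms of $h$ with $v_E>\alpha$ and terms of $\sigma_d$ with $v_E>e_d$ contribute only above $E^{e_d+d\alpha}$. Hence $v(\sigma_d(h,\ldots,h))\geq N_d(\gamma)$, and the coefficient at $N_d(\gamma)$ is $Q_d(c)$.

The minimum $\min_dN_d(\gamma)$ is attained, at finitely many $d$. The sum of the corresponding $Q_d$ is a nonconstant differential polynomial, so it is surjective on $L$. This proves (1), with $N(D)=\min_dN_d(\gamma)$.

This formula also gives the monotonicity in (2). Given $\delta\geq N(D)$, only finitely many $d$ have $N_d(\gamma)\leq\delta$. The largest of the corresponding $N_d^{-1}(\delta)$ is a radius $\gamma^*$ with $N(D(p,\gamma^*))=\delta$.

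For (3), call a ball $D'\subset D$ \emph{good} if $v(\Phi(q))\geq N(D')$ for one, and hence for all, $q\in D'$. The ball $D$ is good. Suppose it contains no zero. By (2), each $q\in D$ is the center of a ball $D_q\subset D$ with $N(D_q)=v(\Phi(q))$. This is the smallest good ball containing $q$. Chains of balls have common points, so Zorn's lemma gives a minimal good ball $D'$. Then $D'=D_q$, and so $v(\Phi(q))=N(D')$, for every $q\in D'$. But by (1), the coefficient of $\Phi(q)$ at $N(D')$ vanishes for some $q\in D'$. This is a contradiction.
\end{proof}

\begin{lemma}\label{L:solution}
Let $w\in L$. The system $z'=\psi$, $\phi=0$ has a solution in $\oo$ in which $y_1$ or $y_2$ equals $E^kw$ for some integer $k\geq1$.
\end{lemma}
\begin{proof}
Let $\Phi_0$ be the function $\Phi$ for $y_2=0$. Then $\Phi_0(0)=0$. If $\Phi_0$ is constant, take $y=(Ew,0)$.

Otherwise fix a ball $D$ with center $0$. Take $k$ larger than the first coordinate of $N(D)$, computed for $\Phi_0$, and put $y_2=E^kw$. By Lemma~\ref{L:unique}, $v_E(\Phi-\Phi_0)\geq k$ on $D$. So $\Phi$ is nonconstant, has the same $N(D)$, and satisfies $v(\Phi(0))\geq N(D)$. Apply Lemma~\ref{L:balls}(3).
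\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:regular}]
Let $\eta\in\kappa(P)^n$ be the generic point. Choose $L\supset\kappa(P)$ containing an element $w$ differentially transcendental over $\kappa(P)$. Number the variables so that $A_i$ has leader $x_i^{(o_i)}$.

Suppose $r\leq n-2$. Put $x_{r+j}=\eta_{r+j}+y_j$ for $j=1,2$, and $x_i=\eta_i$ for $i>r+2$. Let $z$ list the differences $x_i^{(m)}-\eta_i^{(m)}$ with $i\leq r$ and $m<o_i$. The Jacobian of $A_1,\ldots,A_r$ with respect to their leaders is triangular, and it is invertible at $\eta$ by Theorem~\ref{T:char}(1). The formal implicit function theorem therefore solves $A_1=\cdots=A_r=0$ for the $x_i^{(o_i)}-\eta_i^{(o_i)}$ as small series. This turns these equations into a system $z'=\psi$. Differentiating expresses every $x_i^{(m)}-\eta_i^{(m)}$ as a small series. Since $u(\eta)=0$, the polynomial $u$ becomes a small series $\phi$.

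Lemma~\ref{L:solution} gives a zero $x\in(L+\oo)^n$ of $A_1,\ldots,A_r,u$ which projects to $\eta$ and has a coordinate $\eta_i+E^kw$. If $r=n-1$ and $u=0$, the same construction with the single variable $y_1=Ew$ gives such a zero by Lemma~\ref{L:unique}.

Let $P'$ be the ideal of $x$ over $K$. The projection shows that $P'\subset P$. The elements $\eta_i$ and $E$ are differentially algebraic over $K$ and $w$ is not. So $\dim(P')=\infty$, and $P'\neq P$.
\end{proof}

\section{The Dimension Conjecture and the Jacobi Bound Conjecture}

\begin{proof}[Proof of Theorem~\ref{T:two}]
Work first over $\QQ(t)$. By Proposition~\ref{P:isolated}, the maximal ideal $[x,y,z]$ is one of the finitely many components of $F_0,G_0$. So $V(F_0,G_0)$ is the disjoint union of the origin and a closed set. Proposition~\ref{P:removal} gives $F,G$ with $\sqrt{[F,G]}=[x,y,z]$. By substitution,
\begin{equation}\label{E:compress}
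\sqrt{[f_1,f_2,f_3]}=\sqrt{[F(f_1,f_2,f_3),\,G(f_1,f_2,f_3)]}
\end{equation}
for any three elements of any differential $\QQ(t)$-algebra.

For general $K$, choose $t\in K$ with $t'\neq0$ and divide the derivation by $t'$. This changes neither the ring of differential polynomials nor its differential ideals, and it makes $K$ an extension of $\QQ(t)$. Every radical differential ideal is the radical of a finitely generated differential ideal. Repeated use of \eqref{E:compress} lowers the number of generators to two.
\end{proof}

\begin{remark}\label{R:pde}
Suppose $K$ has several commuting derivations, not all zero. Applying \eqref{E:compress} to one nonzero derivation shows that two equations again define every Kolchin closed set. In particular two equations in $x,y$ define the set where $y=0$ and $x$ is constant, which has dimension one. For at least two derivations, this contradicts Janet's conjecture as stated in \cite{Li2026}, which predicts that a finite dimensional component of a square system has dimension zero.
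\end{remark}

\begin{proof}[Proof of Theorem~\ref{T:bound}]
Define the \defi{level} of $x_j^{(m)}$ to be $m-d_j$. Rank derivatives by level, breaking ties by $j$. All derivatives in $u_i$ have level at most $-c_i$. Let $A_1\prec\cdots\prec A_n$ be a characteristic set of $P$, and let $k_1\leq\cdots\leq k_n$ be the levels of the leaders. By Theorem~\ref{T:char}(3),
\[
\dim(P)=\sum_jd_j+\sum_ik_i.
\]
It suffices to prove $k_i\leq-c_i$ for $i=1,n-1,n$. The case $i=1$ is Theorem~\ref{T:char}(2) applied to $u_1$.

Let $i$ be $n-1$ or $n$, and suppose $k_i>-c_i$. The elements with leaders of level at most $-c_i$ are $A_1,\ldots,A_r$, for some $r<i$. Apply Proposition~\ref{P:regular}, with $u=u_n$ if $i=n-1$ and $u=0$ if $i=n$. We obtain a prime differential ideal $P'\subsetneq P$ containing $A_1,\ldots,A_r$ and $u$. By Theorem~\ref{T:char}(2), $P'$ also contains $u_1,\ldots,u_i$. So it contains the whole system, which contradicts the minimality of $P$.
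\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:thresholds}]
\emph{Proof of (2).} Replace each $-\infty$ in the order matrix by $-k$, and take $c_i,d_j$ from Theorem~\ref{T:egervary}. Order the equations so that $c_1\geq c_2\geq c_3$. For $n=3$, the right side of \eqref{E:bound} is $\sum d_j-\sum c_i$, the maximal transversal of the modified matrix. Let $k\to\infty$.
\medskip

\noindent\emph{Proof of (1).} We substitute high derivatives for the variables, as Cohn \cite{Cohn1983} and Li \cite{Li2026} do. Fix $n\geq3$. By Theorem~\ref{T:two}, two elements of $\QQ[t]\{x_1,\ldots,x_n\}$ define the origin over $\QQ(t)$. Let $\nu\geq1$ bound their orders, and let $N>2\nu$.

In these two polynomials replace $t$ by $x_1$, the derivation by $\partial/x_1'$, and the $j$th variable by $x_j^{(N)}$. Clearing powers of $x_1'$ gives $f,g\in\QQ\{x_1,\ldots,x_n\}$ of order at most $N+\nu$. At a differential prime where $x_1'\neq0$, the residue field with derivation $\partial/x_1'$ is an extension of $\QQ(t)$ through $t\mapsto x_1$. At such a prime, therefore,
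\begin{equation}\label{E:locus}
f=g=0\iff x_1^{(N)}=\cdots=x_n^{(N)}=0.
\end{equation}
The prime $P=[x_1^{(N)},\ldots,x_n^{(N)}]$ of $K\{x_1,\ldots,x_n\}$ does not contain $x_1'$. By \eqref{E:locus} it is a component of $f,g$. It has $\dim(P)=nN$ and $\dim^\partial(P)=0$. This proves (1) for $m=2$, and repeating an equation gives every $m$ with $2\leq m<n$. Ritt's theorem on one equation shows that $f$ and $g$ are nonzero.
\medskip

\noindent\emph{Proof of (3).} For $n=3$, the system $0,f,g$ has weak Jacobi number at most $2N+2\nu<3N=\dim(P)$.

For $n\geq4$, put $h=x_1+\cdots+x_n$ and consider the nonzero equations
\[
h,\ h^2,\ \ldots,\ h^{n-2},\ f,\ g.
\]
The prime $P+[h]$ does not contain $x_1'$, so it is a component by \eqref{E:locus}. Its dimension is $(n-1)N\geq3N$, while the weak Jacobi number is again at most $2N+2\nu$.
\end{proof}

In the last example Theorem~\ref{T:bound} applies with $d_j=c_1=\cdots=c_{n-2}=N+\nu$ and $c_{n-1}=c_n=0$. It gives the bound $(n-1)(N+\nu)$, which exceeds the true dimension by $(n-1)\nu$ for every $N$.

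\begin{thebibliography}{99}

\bibitem{ADH2017} M.~Aschenbrenner, L.~van den Dries, and J.~van der Hoeven, \emph{Asymptotic differential algebra and model theory of transseries}, Ann. of Math. Stud., vol.~195, Princeton University Press, 2017.

\bibitem{Berkovich1990} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr., vol.~33, Amer. Math. Soc., 1990.

\bibitem{Cohn1980} R.~M. Cohn, \emph{The Greenspan bound for the order of differential systems}, Proc. Amer. Math. Soc. \textbf{79} (1980), 523--526.

\bibitem{Cohn1983} R.~M. Cohn, \emph{Order and dimension}, Proc. Amer. Math. Soc. \textbf{87} (1983), 1--6.

\bibitem{DZBa} T.~Dupuy and D.~Zureick-Brown, \emph{The Jacobi bound conjecture for generically reduced differential schemes}, arXiv:2603.17991 (2026).

\bibitem{DZBb} T.~Dupuy and D.~Zureick-Brown, \emph{The dimension conjecture implies the Jacobi bound conjecture}, arXiv:2603.17992 (2026).

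\bibitem{Kolchin1973} E.~R. Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem{KMP2009} M.~V. Kondratieva, A.~V. Mikhalev, and E.~V. Pankratiev, \emph{Jacobi's bound for independent systems of algebraic partial differential equations}, Appl. Algebra Engrg. Comm. Comput. \textbf{20} (2009), 65--71.

\bibitem{Kuhlmann2011} F.-V. Kuhlmann, \emph{Maps on ultrametric spaces, Hensel's lemma, and differential equations over valued fields}, Comm. Algebra \textbf{39} (2011), 1730--1776.

\bibitem{Lando1970} B.~A. Lando, \emph{Jacobi's bound for the order of systems of first order differential equations}, Trans. Amer. Math. Soc. \textbf{152} (1970), 119--135.

\bibitem{Levi1942} H.~Levi, \emph{On the structure of differential polynomials and on their theory of ideals}, Trans. Amer. Math. Soc. \textbf{51} (1942), 532--568.

\bibitem{Li2026} W.~Li, \emph{From Janet's conjecture to the differential dimension conjecture and Jacobi's bounds}, arXiv:2612.33865 (2026).

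\bibitem{Neumann1949} B.~H. Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc. \textbf{66} (1949), 202--252.

\bibitem{Ollivier} F.~Ollivier, \emph{Jacobi's bound: Jacobi's results translated in K\H{o}nig's, Egerv\'ary's and Ritt's mathematical languages}, Appl. Algebra Engrg. Comm. Comput. \textbf{34} (2023); arXiv:2109.03620.

\bibitem{Ritt1935} J.~F. Ritt, \emph{Jacobi's problem on the order of a system of differential equations}, Ann. of Math. (2) \textbf{36} (1935), 303--312.

\bibitem{Ritt1950} J.~F. Ritt, \emph{Differential algebra}, Amer. Math. Soc. Colloq. Publ., vol.~33, Amer. Math. Soc., 1950.

\end{thebibliography}

\end{document}
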